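\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Moments and spectral norm of Gaussian random matrices\\
at the critical band width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real and complex Gaussian Hermitian matrices whose variances form a
stochastic matrix with largest entry $1/b$. Under a mild bound on the number of
non-zero entries in a row, we estimate the mean number of eigenvalues outside
the support of the semicircle law, with the exact exponent and uniformly in the
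matrix size $N$. For transitive profiles and for band matrices this determines
the growth rate of the moments $M_{2k}$ when $k$ is of order $b$, and the
spectral norm when $b$ is of order $\log N$.

For band matrices on $\mathbb Z^d$ we find two transitions. The rate
$M_{2k}^{1/2k}$ stays at the spectral edge up to a positive value of $k/b$ if
and only if $d\ge2$. The norm stays there up to a positive value of
$(\log N)/b$ if and only if $d\ge6$.
\end{abstract}

\section{Introduction}

Let $X$ be an $N\times N$ Hermitian matrix with independent centered Gaussian
entries, whose variances sum to one in each row and do not exceed $1/b$. A band
matrix of width $b$ is the basic example. The moments
\[
M_{2k}=\E\Big\{\frac1N\Tr X^{2k}\Big\}
\]
can be studied in three regimes as $b\to\infty$.

If $k$ is fixed, they converge to the Catalan numbers, which gives the
semicircle law on $[-2,2]$; see \cite{GNT}. If $1\ll k\ll b$, they describe the
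edge of the spectrum, and $M_{2k}^{1/2k}\to2$. If $k$ is of order $b$, rare
eigenvalues away from $[-2,2]$ can dominate. The same eigenvalues determine the
norm when $b$ is of order $\log N$. This paper treats the third regime.

\subsection{Estimates for the moments}

Khorunzhiy \cite[Theorem 4.1]{K} bounded the moments of Gaussian band matrices
by their semicircle values times $1+Ck^3/b^2$, provided $k^3/b^2$ is small. He
deduced that the norm converges to the spectral edge if $b\gg(\log N)^{3/2}$,
and he noted that his method does not reach $k$ of order $b$.

Bandeira and van Handel \cite{BH} proved the convergence of the norm for
$b\gg\log N$ and its divergence for $b\ll\log N$. Brailovskaya and van Handel
\cite{BrH} showed that the moments are dominated, for every $k$, by those of a
homogeneous Gaussian matrix of size about $b$. This is the best bound that
depends on $b$ alone. It is attained by block-diagonal matrices and does not
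reflect the geometry of a band. The bounds of \cite{BBH,BKNPW}, which come from
free probability, identify the norm only when $b\gg\log N$.

The fine structure of the edge was studied by Silvestrov \cite{Si} and, for
unimodular entries, by Sodin \cite{So} and by Liu and Zou \cite{LZ}. The last
paper finds the edge scale $b^{-4/(6-d)}$ in dimensions $d<4$, gives tail
bounds there, and points to $6$ as the critical dimension.

\subsection{The critical width}

For $b$ of order $\log N$, a disjoint union of full blocks has eigenvalues away
from $[-2,2]$; see \cite{ASTY}, where it is observed that their presence in this
range depends on the profile. For Erd\H os--R\'enyi graphs the corresponding
window is understood \cite{ADK,TY}. To our knowledge, neither the limit of the
norm nor the growth rate of $M_{2k}$ for $k\asymp b$ was known for band matrices.

We determine both. The answer is a variational formula, valid for band matrices
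in every dimension and for transitive profiles, such as Gaussian weights on any
vertex-transitive graph of large degree. Our estimates are two-sided and exact
up to a factor $e^{o(b)}$. For $k\ll b$ the bounds of \cite{K,BrH} remain finer
than this. Unlike \cite{K}, we assume that the band profile has compact support.

\subsection{Related methods}

The closest earlier result is the large deviation principle of Ducatez,
Guionnet and Husson \cite{DGH}. It concerns real dense matrices, $b\asymp N$,
with a piecewise continuous limiting profile. Our functional (2.2) is the
discrete form of theirs. We need no regularity of the profile, and $N$ may be
arbitrarily large compared with $b$.

Tilting by a random quadratic form is an idea of Guionnet and Husson \cite{GH};
we use Gaussian vectors in place of their spherical integrals. We also use
Nehari's minimization along rays, Maurey's sampling argument, the usual equation
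for outliers of a low-rank perturbation \cite{BN}, and a Combes--Thomas type
decay estimate.

Section 2 contains the general results and Section 3 treats band matrices.
Auxiliary statements are collected in Section 4.

\section{Gaussian ensembles with a stochastic profile}

Let $S=(S_{xy})$ be a symmetric non-negative matrix on a finite or countable set
of sites $\mathcal X$. We assume that
\[
\sum_yS_{xy}=1,\qquad \sup_{x,y}S_{xy}=\frac1b,\qquad
\#\{y:S_{xy}>0\}\le\exp(b^{1/5})\quad\text{for all }x. \tag{2.1}
\]
Sites $x,y$ are adjacent if $S_{xy}>0$. We write $B(x,j)$ for balls in this graph
and $U^{+j}$ for the $j$-neighborhood of a set $U$.

Let $X$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). Its
entries on and above the diagonal are independent centered Gaussian variables,
with $\E X_{xx}^2=2S_{xx}/\beta$ and $\E|X_{xy}|^2=S_{xy}$ for $x\ne y$. If
$\beta=2$, the off-diagonal entries are circular.

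For a set $\Lambda$ of $N$ sites, $X_\Lambda$ is the restriction of $X$ to
$\Lambda$. We denote its moments by $M_{2k}$ and the number of its eigenvalues in
$[z,\infty)$ by $\mathcal N_\Lambda(z)$.

For $z>2$ define $g=g(z)\in(0,1)$ by $z=g+1/g$. Put $h(s)=s-\log(1+s)$ and
\[
\Phi_z(f)=\sum_xh(f_x)-\frac{g^2}2\ip f{Sf},\qquad
I_D(z)=\inf_f\,\sup_{t>0}\Phi_z(tf). \tag{2.2}
\]
The infimum is over non-zero $f\ge0$ with finite support contained in $D$. We
write $I=I_{\mathcal X}$.

\subsection{Main results and the scheme of the proof}

\begin{theorem}
For every $\ep>0$ there is $b_0$ such that the following holds for every $S$
satisfying (2.1) with $b\ge b_0$ and every $z\in[2+\ep,1/\ep]$.

\noindent(a) For every finite set $\Lambda$,
\[
\E\,\mathcal N_\Lambda(z+\ep)\le N\exp\{-\tfrac\beta2I(z)+\ep b\}.
\]
(b) There is a set $\Lambda_0$ with $|\Lambda_0^{+1}|\le\exp(b^{1/4})$ such that
\[
\Prob\{\lmax(X_{\Lambda_0})\ge z-\ep\}\ge\exp\{-\tfrac\beta2I(z)-\ep b\}.
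\]
\end{theorem}

We call $S$ transitive if the permutations of $\mathcal X$ that preserve $S$ act
transitively. Put
\[
\mathcal M(k)=\max\Big\{2k\log2,\ \sup_{z>2}\big[2k\log z-\tfrac\beta2I(z)\big]\Big\},
\qquad
z_*=\sup\big(\{2\}\cup\{z>2:\tfrac\beta2I(z)\le\log N\}\big).
\]

\begin{theorem}
For every $\ep>0$ there is $b_0$ such that the following holds if $S$ is
transitive and satisfies (2.1) with $b\ge b_0$, and $\Lambda=\mathcal X$ is finite.
For all $N$ and all $k\le b/\ep$,
\[
e^{\mathcal M(k)-\ep b}\le M_{2k}\le e^{\mathcal M(k)+\ep b}.
\]
If $\log N\le b/\ep$, then $\Prob\{\,|\,\|X\|-z_*|>\ep\}\le\ep$.
\end{theorem}

\noindent{\it Remark.} Lemma 2.1 below gives $I(z)\ge b\int_2^z\sqrt{s^2-4}\,ds$.
For GUE and GOE the function $f=g^{-2}-1$ gives equality, and we recover the
classical rate \cite{BDG}. Replacing $I$ by this lower bound gives, on the
exponential scale, the estimate of \cite{BrH}. For band matrices it has the
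wrong order near $z=2$ (Theorem 3.2).

\medskip
The proof has three steps. We first treat blocks of $O(b)$ sites, where the
other sites are replaced by a deterministic potential. We then show that, on a
set of at most $\exp(b^{1/4})$ sites, a large eigenvalue comes from one of
$e^{o(b)}$ such blocks. Finally, integration by parts removes the restriction
on the size.

In the proofs, $z$ lies in a fixed compact subset of $(2,\infty)$. The symbol
$o(\cdot)$ refers to $b\to\infty$ and is uniform in $S$, in $z$ and in the sets
involved. It may depend on a small parameter $\eta$, while the constants $c,C$
do not. Functions on sites are identified with diagonal matrices, and operations
such as $|w|^2$ act coordinatewise. Inequalities between matrices are
inequalities of quadratic forms.

\subsection{The variational problem}

Put
\[
\omega(s)=h(s)-\frac{s^2}{2(1+s)}=\frac12\int_0^s\frac{\sigma^2\,d\sigma}{(1+\sigma)^2}.
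\]
Then $\omega(s)\ge(s-1)/8$ for $s\ge0$.

\begin{lemma}
(i) Let $D$ be finite and $I_D(z)<\infty$. There is a non-zero $f\ge0$ supported
in $D$ such that
\[
\frac f{1+f}=g^2Sf\ \text{ on }D,\qquad I_D(z)=\Phi_z(f),\qquad \|f\|_1\le CI_D(z).
\tag{2.3}
\]
(ii) We have $0\le I(z)\le z^2b$, and
$I(z')-I(z)\ge b\int_z^{z'}\sqrt{s^2-4}\,ds$ for $z'>z$.

\noindent(iii) For every $\eta>0$ there is $D$ with $|D|\le C_\eta b$ and
$I_D(z)\le I(z)+\eta b$.
\end{lemma}

\begin{proof}
(i) Let $\psi\ge0$ be non-zero. If $\ip\psi{S\psi}=0$, the supremum in (2.2) is
infinite. Otherwise
\[
t^{-1}\partial_t\Phi_z(t\psi)=\sum_x\frac{\psi_x^2}{1+t\psi_x}-g^2\ip\psi{S\psi}
\tag{2.4}
\]
decreases strictly from a positive to a negative value. The supremum is then
attained at a unique point $t(\psi)$, which is smooth in $\psi$.

The supremum is lower semicontinuous and homogeneous of degree zero in $\psi$,
so it has a minimizer $\psi$. For $f=t(\psi)\psi$, minimality gives
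$\partial_x\Phi_z(f)\ge0$ on $D$, with equality where $f_x>0$. Where $f_x=0$ this
derivative equals $-g^2(Sf)_x\le0$, so it vanishes there too. This is the
equation in (2.3), and it implies $\Phi_z(f)=\sum\omega(f_x)$.

Summing the equation over $D$ gives
\[
(1-g^2)\|f\|_1\le\sum_x\frac{f_x^2}{1+f_x}=g^2\ip f{Sf}. \tag{2.5}
\]
The terms with $f_x\le(1-g^2)/2$ contribute at most half of the left-hand side.
The others are bounded by $C\omega(f_x)$. Hence $\|f\|_1\le CI_D(z)$.

(ii) At a maximum point $x$ of $f$, the equation gives $1/(1+f_x)\le g^2$.
Therefore $1-g^2\le f_x/(1+f_x)\le g^2\|f\|_1/b$. By (2.5),
$\ip f{Sf}\ge b(1-g^2)^2/g^4$.

As a function of $s=g^2$, $I_D$ is non-increasing. Keeping $\psi$ fixed, we see
that its upper right derivative is at most
$-\frac12\ip f{Sf}\le-b(1-s)^2/(2s^2)$. We integrate, return to the variable $z$,
and take the infimum over $D$. This gives the second assertion. For the first,
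use $\Phi_z(t1_x+t1_y)\le2t-g^2t^2S_{xy}$ and $1/g\le z$.

(iii) Take $f$ as in (i) with $\Phi_z(f)\le I(z)+\eta b/2$, so that
$\|f\|_1\le Cb$. Let $D=\{f>\delta\}$ and $f'=f1_D$. Then $|D|\le Cb/\delta$, and
the equation gives $g^2\ip{f-f'}{Sf}\le\delta\|f\|_1$. Using also (2.5), we get
\[
\Phi_z(tf')\le\Phi_z(f)+t^2\delta\|f\|_1,\qquad
\Phi_z(tf')\le\big(t-\tfrac12t^2(1-g^2-2\delta)\big)\|f\|_1 .
\]
For small $\delta$ the second bound is negative when $t>C$. For $t\le C$ we use
the first one, with $\delta$ a small multiple of $\eta$.
\end{proof}

\subsection{Main technical result}

Let $D$ be a set of $n$ sites. For a Hermitian matrix $Y$ on $D$ put
\[
r=S1_D,\qquad Z=g^{-1}+gr=z-g(1-r),\qquad A_D(z,Y)=Z-Y .
\]
The potential $g(1-r)$ represents the sites outside $D$. For $z<z'$,
\[
z'-z\le A_D(z',Y)-A_D(z,Y)\le C(z'-z). \tag{2.6}
\]

\begin{proposition}
Fix $K$ and let $n\le Kb$.

\noindent(a) The probability that $A_D(z,X_D)$ is not positive definite is at most
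$\exp\{-\frac\beta2I(z)+o(b)\}$.

\noindent(b) Let $I_D(z)\le Kb$, and fix $\ep>0$ with $z-2\ep\ge2$. There is a
constant $R$ such that $\Lambda_0=D^{+R}$ satisfies
\[
\Prob\{\lmax(X_{\Lambda_0})\ge z-\ep\}\ge\exp\{-\tfrac\beta2I_D(z)-o(b)\}.
\]
\end{proposition}

In both parts, vectors $w$ on $D$ are real if $\beta=1$ and complex if $\beta=2$.
We put
\[
\mathcal L(w,Y)=\exp\Big\{\frac\beta2\Big[\ip w{Yw}-\frac12\ip{|w|^2}{S|w|^2}\Big]\Big\}.
\]
This is the density, with respect to the law of $X_D$, of the law of
$X_D+\Delta_w$, where $(\Delta_w)_{xy}=S_{xy}w_x\bar w_y$. In particular
$\E\mathcal L(w,X_D)=1$.

For $f\ge0$ on $D$ put $\rho=g(1+f)$. Let $\pi$ be the density of the centered
Gaussian vector with independent coordinates and $\E|w_x|^2=\rho_x$. With
$F(z)=-n\log g+\frac12g^2\sum_{x\in D}r_x$, expanding the terms gives
\[
\ip\rho Z-n-\sum_x\log\rho_x-F(z)-\tfrac12\ip\rho{S\rho}=\Phi_z(f). \tag{2.7}
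\]

\subsubsection{The estimate from above}

By Lemma 4.1 and (4.1), there is a constant $K'$ such that $A_D(K',X_D)$ is
positive definite outside an event of probability $e^{-z^2b}$. This event is
negligible by Lemma 2.1(ii).

Suppose that $A_D(K',X_D)$ is positive definite and $A_D(z,X_D)$ is not. By (2.6)
there is a point $z'\in z+\eta\mathbb N$, $z'\le K'+2\eta$, at which
$A=A_D(z',X_D)$ has its lowest eigenvalue in $[\eta,C\eta]$. Let $v$ be a
corresponding unit eigenvector, chosen measurably, and let $G=A^{-1}$. Until the
end of this subsection $g$ and $Z$ are taken at $z'$.

We split the event according to $z'$ and to a vector $\hat a$ from Lemma 4.4 such
that $|S(|v|^2-\hat a)|\le\eta/b$ on $D$. By Lemma 4.3 and (4.1), after discarding
an event of probability $C_\eta\exp(-b^{3/2}/4)$ we may assume that
\[
\sum_x|G_{xx}-g|=o(b),\qquad\log\det A=F(z')+o(b). \tag{2.8}
\]
There remain $e^{o(b)}$ events. Fix one of positive probability, $\mathcal E$, and
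let $\bar\E$ denote expectation conditional on it.

Put $\psi=\bar\E|v|^2$ and $f=t\psi$, where $0<t\le t_0=(K+8z^2)b$. Given $X_D$,
let $w=\sqrt{gt}\,v+w_0$, where $w_0$ is a centered Gaussian vector with
covariance $G$, circular if $\beta=2$. Let $p(w|X_D)$ be the conditional density
of $w$. Then
\[
1=\E\int\mathcal L(w,X_D)\pi(w)\,dw\ge\Prob(\mathcal E)\,
\bar\E\,\frac{\mathcal L(w,X_D)\pi(w)}{p(w|X_D)} .
\]
We apply Jensen's inequality and substitute $X_D=Z-A$. This gives
\begin{align*}
-\frac2\beta\log\Prob(\mathcal E)\ge\bar\E\Big\{&\ip{|w|^2}{Z-1/\rho}
-\sum_x\log\rho_x-\log\det A\\
&-\tfrac12\ip{|w|^2}{S|w|^2}-gt\ip v{Av}\Big\}. \tag{2.9}
\end{align*}
The last term is $O(\eta b)$. By (2.8), $\|\bar\E|w|^2-\rho\|_1=o(b)$, so the
first term has expectation $\ip\rho Z-n+o(b)$.

For the quartic term put $\rho'_x=G_{xx}+gt|v_x|^2$. By Wick's formula, the
expectation of $\ip{|w|^2}{S|w|^2}$ given $X_D$ differs from $\ip{\rho'}{S\rho'}$ by
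at most
\[
\frac2b\big(\|G\|_\HS^2+2gt\|G\|_\HS\big)=o(b).
\]
On $\mathcal E$ we have $|S(\rho'-\rho)|\le C\eta+o(1)$ on $D$, and
$\|\rho'+\rho\|_1\le Cb$. Thus $\ip{\rho'}{S\rho'}=\ip\rho{S\rho}+O(\eta b)+o(b)$.
Now (2.7)--(2.9) yield
\[
-\frac2\beta\log\Prob(\mathcal E)\ge\Phi_{z'}(t\psi)-C\eta b-o(b).
\]

If the supremum of $\Phi_{z'}(t\psi)$ over all $t>0$ is attained at some
$t\le t_0$, we choose this $t$ and get $\Phi_{z'}(t\psi)\ge I(z')\ge I(z)$.
Otherwise (2.4) is non-negative at $t_0$, and then
\[
\Phi_{z'}(t_0\psi)\ge\sum_x\omega(t_0\psi_x)\ge(t_0-n)/8\ge z^2b\ge I(z).
\]
Since $\eta$ is arbitrary, part (a) is proved.

\subsubsection{The estimate from below}

Take $f$ from (2.3). Then $\|\rho\|_1\le Cb$, and the equation for $f$ becomes
\[
1/\rho+S\rho=Z\quad\text{on }D. \tag{2.10}
\]
Let $\mathcal W$ be the set of $w$ such that $|\ip\chi{|w|^2-\rho}|\le b^{7/8}$ for
each of the functions
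\[
\chi=1,\qquad\chi=bS_{x\,\cdot}\,,\qquad\chi=b^2S_{x\,\cdot}S_{\cdot\,y},
\qquad x,y\in D.
\]
All these functions take values in $[0,1]$.

We claim that $\pi(\mathcal W)\ge e^{-o(b)}$. At most $C\sqrt b$ sites have
$\rho_x>\sqrt b$. At these sites we require $\big||w_x|^2/\rho_x-1\big|\le b^{-1/4}$,
which has probability at least $\exp(-C\sqrt b\log b)$. Their contribution to
$\ip\chi{|w|^2-\rho}$ is then $O(b^{3/4})$. By Bernstein's inequality, the
contribution of the other sites exceeds $b^{7/8}/2$ in modulus with probability
at most $2\exp(-cb^{1/4})$. A union bound over $\chi$ proves the claim.

Next we show that, for $w\in\mathcal W$,
\[
\|\Delta_w\|_\HS\le C,\qquad\lmax(\Delta_w)=1/g+o(1). \tag{2.11}
\]
The first bound follows from $\|w\|^2\le Cb$. For the second, note that
$\Delta_w$ is unitarily equivalent to a matrix with non-negative entries, so
$\lmax(\Delta_w)=\|\Delta_w\|$.

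Write $S_D$ for the restriction of $S$ to $D$. In
$\Tr\Delta_w^j=\Tr(S_D|w|^2)^j$ we replace the factors $|w|^2$ by $\rho$, one at
a time. The entries of $S_D(|w|^2-\rho)S_D$ are at most $b^{-9/8}$ in modulus. So
for fixed $j\ge2$ the trace changes by $O(b^{-1/8})$. Every Hermitian $\Delta$
satisfies $\|\Delta\|^{2j}\le\Tr\Delta^{2j}\le\|\Delta\|^{2j-2}\|\Delta\|_\HS^2$.
Hence $\|\Delta_w\|$ differs by $o(1)$ from the spectral radius of $S_D\rho$.

On each connected component of $D$, (2.3) shows that $f$ is either positive or
identically zero. In the first case $f/(1+f)$ is a positive eigenvector of
$S_D\rho$ with eigenvalue $1/g$. In the second case the spectral radius is at
most $g$. This proves (2.11).

Now draw $w$ from $\pi$ conditioned on $\mathcal W$, independently of $X$, and
put $Y=X_{\Lambda_0}+\Delta_w$. The law of $Y$ has density
\[
L(Y)=\pi(\mathcal W)^{-1}\int_{\mathcal W}\mathcal L(w,Y_D)\pi(w)\,dw
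\]
with respect to the law of $X_{\Lambda_0}$. We apply Lemma 4.2 twice, conditionally
on $w$. Each conclusion holds with probability $1-o(1)$.

First let $G=(z-\ep-X_{\Lambda_0})^{-1}$. For a large constant $R$, the top
eigenvalue of $G^{1/2}\Delta_wG^{1/2}$ is close to $g(z-\ep)/g(z)>1$. Therefore
$\lmax(Y)>z-\ep$.

Next let $G=A_D(z+\eta,X_D)^{-1}$. The top eigenvalue is now
$g(z+\eta)/g(z)+o(1)<1$. Therefore $A_D(z+\eta,Y_D)$ is positive definite, and
$A'=A_D(z+2\eta,Y_D)\ge\eta$. Lemma 4.3 gives $\log\det A'=F(z)+O(\eta b)+o(b)$.

It remains to bound $L(Y)$ on this event. For vectors $w\in\mathcal W$,
\[
\tfrac12\ip{|w|^2}{S|w|^2}=\ip{|w|^2}{S\rho}-\tfrac12\ip\rho{S\rho}+o(b).
\]
By (2.10), the quadratic form in the exponent of $\mathcal L\pi$ is then
$-\frac\beta2\ip w{A_D(z,Y_D)w}$. Replacing $A_D(z,Y_D)$ by $A'$ costs $O(\eta b)$,
by (2.6). We extend the integral to all $w$ and obtain
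\[
\frac2\beta\log L(Y)\le\tfrac12\ip\rho{S\rho}-\sum_x\log\rho_x-F(z)+C\eta b+o(b).
\]
By (2.10), $\ip\rho Z-n=\ip\rho{S\rho}$. So (2.7) shows that the right-hand side
equals $I_D(z)+C\eta b+o(b)$.

Thus, with probability at least $1/2$ under the law of $Y$, the largest eigenvalue
exceeds $z-\ep$ and $L\le\exp\{\frac\beta2I_D(z)+C\eta b+o(b)\}$. Changing the
measure back proves part (b). \qed

\subsection{Sets of moderate size}

\begin{proposition}
Fix $\ep>0$. If $|\Lambda|\le\exp(b^{1/4})$, then
\[
\Prob\{\lmax(X_\Lambda)\ge z+\ep\}\le\exp\{-\tfrac\beta2I(z)+o(b)\}.
\]
\end{proposition}

\begin{proof}
Put $\eta=\ep/5$ and $\delta=\eta^2/(32z^2)$. For each vector $\hat a$ given by
Lemma 4.4 with accuracy $\delta/2$, define subsets of $\Lambda$ by
\[
D_1=\{S\hat a>\delta/(2b)\},\qquad D_{i+1}=D_i\cup\{S1_{D_i}>\eta^2\},
\qquad i\le\lceil\eta^{-2}\rceil .
\]
We have $|D_1|\le2b/\delta$ and $|D_{i+1}|\le(1+\eta^{-2})|D_i|$. So we obtain a
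family $\mathcal D$ of $e^{o(b)}$ sets, each of size at most $C_\eta b$.

Let $a$ be a probability vector on $\Lambda$, and let $\hat a$ approximate it. For
some $i$ we have $a(D_{i+1}\setminus D_i)\le\eta^2$. The set $D=D_i$ then satisfies
\[
Sa\le\delta/b\ \text{ on }\Lambda\setminus D,\qquad
\sum_{y\in\Lambda\setminus D}a_y(S1_D)_y\le2\eta^2. \tag{2.12}
\]

Fix $D\in\mathcal D$. Let $X'$ be $X_\Lambda$ with the block $D\times D$ replaced by
zero, and let $S'$ be its profile. Put $\gamma=1/\eta$ on $D$, $\gamma=g$ on
$\Lambda\setminus D$, and $V=1/\gamma+S'\gamma$. With $r=S1_D$,
\[
V\le\eta+g(1-r)\ \text{ on }D,\qquad V\le z+r/\eta\ \text{ on }\Lambda\setminus D.
\]
Consider the supremum of $\ip v{(X'-V)v}$ over unit vectors $v$ for which $a=|v|^2$
satisfies (2.12). By Lemma 4.1 its median is at most $o(1)$. For each such $v$ the
variance is at most $4\sum_{y\notin D}a_y(Sa)_y\le4\delta/b$. By Gaussian
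concentration, the supremum exceeds $\eta$ with probability at most
$\exp\{-\eta^2b/(32\delta)\}=e^{-z^2b}$.

If it does not exceed $\eta$, each such $v$, with restriction $v_D$ to $D$, satisfies
\[
\ip v{X_\Lambda v}\le z-\ip{v_D}{A_D(z,X_D)v_D}+4\eta .
\]
The top eigenvector satisfies (2.12) for some $D\in\mathcal D$. So, outside the
exceptional events, $\lmax(X_\Lambda)\ge z+\ep$ implies that one of the matrices
$A_D(z,X_D)$ is not positive definite. Proposition 2.1(a) and a union bound
complete the proof.
\end{proof}

\subsection{Proof of Theorem 2.1}

Part (b) follows from Lemma 2.1(iii), Proposition 2.1(b) with $\ep/2$ in place of
$\ep$, and the last condition in (2.1). We prove (a) with $3\ep$ in place of $\ep$.
Write $X=X_\Lambda$ and measure distances in the graph induced on $\Lambda$. Put
\[
z_0=z+\ep,\qquad z_1=z+2\ep,\qquad t=z^2b/\ep,\qquad
\varphi(\lambda)=\big(1+e^{-t(\lambda-z-3\ep)}\big)^{-1}.
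\]
Choose $\ell=\lceil C\log b\rceil$ so that $t(z/z_0)^{2\ell}$ and $t(z_0/z_1)^{2\ell}$
are $o(1)$. By (2.1), balls of radius $O(\ell)$ have at most $\exp(b^{1/4})$ sites.

\subsubsection{Integration by parts}

Let $\lambda_i,v_i$ be the eigenvalues and orthonormal eigenvectors of $X$, and let
$a_i=|v_i|^2$. Denote divided differences by $\varphi[\lambda,\mu]$. Gaussian
integration by parts gives
\[
\E\sum_i\lambda_i\varphi(\lambda_i)=\E\sum_{i,j}\varphi[\lambda_i,\lambda_j]\,\Gamma_{ij},
\qquad
\Gamma_{ij}=\ip{a_i}{Sa_j}+1_{\beta=1}\ip{v_iv_j}{S(v_iv_j)}. \tag{2.13}
\]
The inequality between the arithmetic and geometric means bounds the modulus of
the second term of $\Gamma_{ij}$ by the first. Hence $\Gamma$ is symmetric and
non-negative, with row sums at most $2$. We bound the double sum by twice the sum
over $\lambda_j\le\lambda_i$.

Since $0\le\varphi'\le t\varphi$ and $\varphi(z_1)\le e^{-z^2b}$, the terms with
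$\lambda_i<z_1$ contribute at most $4Nte^{-z^2b}$. The corresponding terms on the
left of (2.13) are each at least $-e^{-z^2b}$. For $\lambda\ge z_1$ and $\mu\le\lambda$,
\[
\varphi[\lambda,\mu]\le\varphi(\lambda)\big(q(\mu)+t1_{\mu>z_0}\big),\qquad
q(\mu)=\frac{1_{\mu\le z_0}}{z_1-\mu}.
\]
If $\beta=1$, the second term of $\Gamma_{ij}$, summed over $j$ with weight
$q(\lambda_j)$, equals $\sum_{x,y}S_{xy}q(X)_{xy}v_i(x)v_i(y)$. This is $o(1)$ by
Schur's test, because $\sum_yS_{xy}|q(X)_{xy}|\le b^{-1/2}/\ep$. With
$\tilde q(\mu)=q(\mu)+2t1_{\mu>z_0}$, we obtain
\[
\E\sum_{\lambda_i\ge z_1}\lambda_i\varphi(\lambda_i)\le
2\,\E\sum_{\lambda_i\ge z_1}\varphi(\lambda_i)
\Big[\sum_y(Sa_i)_y\,\tilde q(X)_{yy}+o(1)\Big]+CNte^{-z^2b}. \tag{2.14}
\]

\subsubsection{Good and bad sites}

Call $y$ good if the ball $B=B(y,\ell)$ satisfies $\|X_B\|\le z$ and
$((z_1-X_B)^{-1})_{yy}\le1$. By Lemmas 4.1 and 4.2, with probability $1-o(1)$ both
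inequalities hold with a fixed margin. They then survive perturbations of small
Hilbert--Schmidt norm. By (4.1), a site is bad with probability at most $e^{-cb}$.

For all real $\mu$,
\[
\tilde q(\mu)\le\frac{1-(\mu/z_1)^{2\ell}}{z_1-\mu}+(2t+1/\ep)(\mu/z_0)^{2\ell}.
\]
The right-hand side is a polynomial of degree $2\ell$, so its $yy$ entry is the same
for $X$ and for $X_B$. Hence $\tilde q(X)_{yy}\le1+o(1)$ at good sites. At all sites
$\tilde q(X)_{yy}\le3t$. If $\Xi$ is the set of bad sites, the square bracket in
(2.14) is therefore at most $1+o(1)+3t\,a_i(\Xi^{+1})$.

Call a connected component $\mathcal C$ of $\Xi^{+(\ell+1)}$ tame if
$\|X_{\mathcal C}\|\le z_0$. For $x\in\Xi^{+1}\cap\mathcal C$ we have
$B(x,\ell)\subset\mathcal C$, and so
$v_i(x)=\lambda_i^{-\ell}(X_{\mathcal C}^\ell v_i)(x)$. If $\mathcal C$ is tame and
$\lambda_i\ge z_1$, it follows that
\[
a_i(\Xi^{+1}\cap\mathcal C)\le(z_0/z_1)^{2\ell}a_i(\mathcal C).
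\]
Thus the tame components together contribute $o(1)$ to the bracket.

Let $\Xi'$ be the union of the other components. We have
$\sum_ia_i(\Xi')=|\Xi'|$ and $\varphi\le1$. So (2.14) gives
\[
(z_1-2-o(1))\,\E\sum_{\lambda_i\ge z_1}\varphi(\lambda_i)
\le6t\,\E|\Xi'|+CNte^{-z^2b}. \tag{2.15}
\]

It remains to estimate $\Prob\{x\in\Xi'\}$. Fix an integer $p$, and let $\mathcal C$
be the component of $x\in\Xi'$. If $\mathcal C\subset B(x,5p\ell)$, the restriction
of $X$ to this ball has norm greater than $z_0$. By Proposition 2.2 for $X$ and
$-X$, this has probability at most $\exp\{-\frac\beta2I(z)+o(b)\}$.

Otherwise $\mathcal C$ contains sites at distances $5\ell,10\ell,\dots,5p\ell$ from $x$.
Each is within distance $\ell+1$ of a bad site. These $p$ bad sites have disjoint
balls of radius $\ell$, and the matrices on disjoint balls are independent. A union
bound gives probability at most $\exp(pb^{1/4}-cpb)$, which is less than
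$e^{-z^2b}$ for a large constant $p$.

Finally, $\mathcal N_\Lambda(z+3\ep)\le2\sum_{\lambda_i\ge z_1}\varphi(\lambda_i)$ and
$I(z)\le z^2b$. Part (a) now follows from (2.15). \qed

\subsection{Proof of Theorem 2.2}

Call two sets separated if they are disjoint and non-adjacent. Let $\Lambda_0$ be
given by Theorem 2.1(b). A uniformly chosen automorphism of $S$ maps $\Lambda_0$ to
a set meeting a given set $U$ with probability at most $|\Lambda_0||U|/N$. A greedy
choice therefore gives at least $N/|\Lambda_0^{+1}|^2=Ne^{-o(b)}$ pairwise separated
copies of $\Lambda_0$.

The restriction of $X$ to their union is block-diagonal with independent blocks.
By interlacing and Theorem 2.1(b), for every fixed $\eta>0$,
\begin{gather*}
\E\,\mathcal N_\Lambda(z-\eta)\ge Ne^{-\frac\beta2I(z)-o(b)},\tag{2.16}\\
\Prob\{\lmax(X)<z-\eta\}\le\exp\big\{-Ne^{-\frac\beta2I(z)-o(b)}\big\}.\tag{2.17}
\end{gather*}

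\noindent{\it Moments.} By Lemma 2.1(ii), the supremum in $\mathcal M(k)$ can be
restricted to $z\le K$, where $K$ depends on $\ep$ only. By (4.2), for large $K$ the
eigenvalues with $|\lambda|>K$ contribute at most $K^{-2k}M_{4k}\le1$ to $M_{2k}$.
Put $z_j=2+j\eta$. Since $-X$ has the same law as $X$,
\[
M_{2k}\le1+(2+2\eta)^{2k}+\frac2N\sum_{j\ge1,\ z_j\le K}
(z_j+2\eta)^{2k}\,\E\,\mathcal N_\Lambda(z_j+\eta).
\]
By Theorem 2.1(a), this is at most $\exp\{\mathcal M(k)+C\eta b+o(b)\}$.

For the lower bound, the semicircle law gives $M_{2k}\ge c_\eta(2-\eta)^{2k}$. This
accounts for the term $2k\log2$ and for all $z\le2+2\eta$. For larger $z$ we use
$M_{2k}\ge N^{-1}(z-\eta)^{2k}\E\,\mathcal N_\Lambda(z-\eta)$ and (2.16). Taking $\eta$
small proves the first assertion.

\medskip\noindent{\it Norm.} By Lemma 2.1(ii), $z_*$ is bounded and
$\frac\beta2I(z_*+\ep/2)\ge\log N+cb$. Theorem 2.1(a) then gives
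$\Prob\{\|X\|>z_*+\ep\}=o(1)$.

If $z_*\le2+3\ep/4$, the lower bound follows from the semicircle law. Otherwise
$\frac\beta2I(z_*-\ep/2)\le\log N-cb$, and we apply (2.17). \qed

\section{Gaussian band random matrices}

Let $u\ge0$ be a compactly supported function on $\mathbb R^d$. We assume that $u$
is a non-increasing function of some norm, is continuous at the origin, and is
normalized by $u(0)=\int u=1$. The indicator of $(-1/2,1/2)^d$ is an example. On
$\mathcal X=\mathbb Z^d$ put
\[
S_{xy}=\frac1b\,u\Big(\frac{x-y}W\Big),\qquad
b=\sum_{x\in\mathbb Z^d}u\Big(\frac xW\Big)=W^d(1+o(1)).
\]
Condition (2.1) holds for large $W$. We take $\Lambda=\{1,\dots,L\}^d$, so that $N=L^d$.
For $d=1$ and $\beta=2$, the band matrix of \cite{K} is $X_\Lambda$ multiplied by a
scalar $\frac12+o(1)$.

The continuous counterpart of (2.2) is
\[
\Psi_z(F)=\int h(F)-\frac{g^2}2\ip F{u*F},\qquad J(z)=\inf_F\,\sup_{t>0}\Psi_z(tF).
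\tag{3.1}
\]
Here $F\ge0$ runs over the non-zero bounded functions with compact support.

\subsection{Main results}

\begin{theorem}
Let $W\to\infty$ and $L/W\to\infty$.

\noindent(a) If $k/b\to\kappa\in(0,\infty)$, then
\[
M_{2k}^{1/2k}\to\mu(\kappa)=\max\Big\{2,\ \sup_{z>2}\,z\,e^{-\beta J(z)/(4\kappa)}\Big\}.
\]
(b) If $(\log N)/b\to\tau\in[0,\infty)$, then in probability
\[
\|X_\Lambda\|\to\lambda(\tau)=\sup\big(\{2\}\cup\{z>2:\tfrac\beta2J(z)\le\tau\}\big).
\]
\end{theorem}

\begin{theorem}
If $d\le5$, then $J(z)\asymp(z-2)^{(6-d)/4}$ as $z\downarrow2$. If $d\ge6$, then
$0<J(2+)<\infty$. This has the following consequences.

\noindent(a) If $d=1$, then $\mu(\kappa)-2\asymp\kappa^4$ as $\kappa\to0$. If $d\ge2$,
then $\mu(\kappa)=2$ exactly when
\[
\kappa\le\kappa_*=\frac\beta4\inf_{z>2}\frac{J(z)}{\log(z/2)},
\qquad\text{and }0<\kappa_*<\infty .
\]
(b) If $d\le5$, then $\lambda(\tau)-2\asymp\tau^{4/(6-d)}$ as $\tau\to0$. If $d\ge6$,
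then $\lambda(\tau)=2$ exactly when $\tau\le\frac\beta2J(2+)$.
\end{theorem}

\noindent{\it Remark.} In these terms, the comparison of \cite{BrH} gives the upper
bounds $\mu(\kappa)-2\le C\kappa^2$ and $\lambda(\tau)-2\le C\tau^{2/3}$ in all
dimensions. Theorem 3.2 shows that neither has the correct order in any dimension.
It also shows that $b\gg\log N$ is necessary for convergence of the norm to $2$
when $d\le5$, and is not necessary when $d\ge6$.

\subsection{Proof of Theorem 3.1}

We claim that for fixed $z>2$, small $\ep>0$ and all large $W$,
\[
I(z+\ep)\ge bJ(z),\qquad I_D(z-\ep)\le b(J(z)+\ep), \tag{3.2}
\]
where $D$ is a cube of side $O(W)$.

Put $Q_x=(x+[0,1)^d)/W$ and fix $\theta>1$. For large $W$, $s\in Q_x$ and $s'\in Q_y$,
\[
\theta^{-1}u(\theta(s-s'))\le u\big((x-y)/W\big)\le\theta\,u((s-s')/\theta). \tag{3.3}
\]
For $s-s'$ in a small fixed ball this follows from continuity at the origin.
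Outside that ball it follows from monotonicity.

Given $f$, define $F(s)=f_x$ for $\theta s\in Q_x$. By (3.3),
\[
\sum_xh(tf_x)=(\theta W)^d\int h(tF),\qquad
\ip f{Sf}\le b^{-1}W^{2d}\theta^{2d+1}\ip F{u*F}.
\]
For $\theta$ close to $1$ and large $W$ we have $g(z+\ep)^2\theta^{d+1}W^d/b\le g(z)^2$.
Hence $\Phi_{z+\ep}(tf)\ge(\theta W)^d\Psi_z(tF)$, which gives the first inequality
in (3.2).

Conversely, take $F$ nearly optimal in (3.1), and let $f_x$ be the average of
$F(\theta\,\cdot)$ over $Q_x$. Convexity of $h$ and (3.3) give
\[
\sum_xh(tf_x)\le(W/\theta)^d\int h(tF),\qquad
\ip f{Sf}\ge b^{-1}W^{2d}\theta^{-2d-1}\ip F{u*F}.
\]
So $\Phi_{z-\ep}(tf)\le(W/\theta)^d\Psi_z(tF)$, which gives the second inequality.

Combining (3.2) with Lemma 2.1(ii), we also obtain
\[
J(z')-J(z)\ge\int_z^{z'}\sqrt{s^2-4}\,ds,\qquad 2<z<z'. \tag{3.4}
\]

For the cube $D$ in (3.2), the set $\Lambda_0$ of Proposition 2.1(b) lies in a cube
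of side $O(W)$. Therefore $\Lambda$ contains at least $cN/b$ separated translates of
it. Thus Theorem 2.1(a), (2.16) and (2.17) hold with $bJ$ in place of $I$, for each
fixed $z$. The semicircle law holds because $L/W\to\infty$. The argument of
subsection 2.6 uses only finitely many values of $z$. It now applies, with (3.4) in
place of Lemma 2.1(ii). \qed

\subsection{Proof of Theorem 3.2}

Put $m=1-g^2$, so that $m\asymp(z-2)^{1/2}$, and let $\nu=\max\{3-d/2,0\}$. We show
that $J(z)\asymp m^\nu$ for small $m$. Since $u$ is an even probability density with
compact support, $1-\hat u(\xi)\asymp\min\{1,|\xi|^2\}$. Hence
\[
\mathcal Q(F):=\|F\|_2^2-g^2\ip F{u*F}\asymp
\int\big(m+\min\{1,|\xi|^2\}\big)|\hat F(\xi)|^2\,d\xi . \tag{3.5}
\]
We also use the elementary bounds
\[
\frac{s^3}{3(1+s)}\le\frac{s^2}2-h(s)\le\frac{s^3}3 .
\]

\noindent{\it Upper bound.} For $d\ge6$ it is enough that $J$ is finite and
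increasing. For $d\le5$ take $F(s)=F_0(\sqrt m\,s)$, where $F_0$ is a fixed smooth
bump function with values in $[0,1]$. Then $\mathcal Q(F)\le Cm^{1-d/2}$, and
\[
\Psi_z(tF)\le m^{-d/2}\Big(Cmt^2-\frac{ct^3}{1+t}\Big).
\]
For small $m$ the right-hand side is positive only if $t\le C'm$. Thus
$J(z)\le Cm^{3-d/2}$.

\medskip\noindent{\it Lower bound.} Let $0<\delta<1$. Write $F=F_1+F_2$ with
$F_1=\min\{F,\delta\}$, and put $\mathcal Q_1=\mathcal Q(F_1)$. By convexity,
$h(F)\ge h(F_1)+\delta F_2/2$. Therefore
\[
\Psi_z(F)\ge\tfrac12\mathcal Q_1-\tfrac13\|F_1\|_3^3
+\big(\tfrac\delta2-\|u*F\|_\infty\big)\|F_2\|_1 . \tag{3.6}
\]
H\"older's inequality gives $\|u*F\|_\infty\le\|F_1\|_3+\|F_2\|_1$.

Split $F_1=F'+F''$ by a smooth Fourier cutoff, with $\hat F'$ supported in
$|\xi|\le2$ and $\hat F''$ in $|\xi|\ge1$. By (3.5),
\[
\|\nabla F'\|_2^2+m\|F'\|_2^2+\|F''\|_2^2\le C\mathcal Q_1 .
\]
Since $\|F''\|_\infty\le C\delta$, we get $\|F''\|_3^3\le C\delta\mathcal Q_1$. For
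$d\le6$, the Gagliardo--Nirenberg inequality gives
$\|F'\|_3\le C\|\nabla F'\|_2^{d/6}\|F'\|_2^{1-d/6}$. For $d>6$, the Bernstein and
Sobolev inequalities give $\|F'\|_3\le C\|F'\|_{2d/(d-2)}\le C\|\nabla F'\|_2$. In all
dimensions, then,
\[
\|F_1\|_3^3\le C\delta\mathcal Q_1+Cm^{-\nu/2}\mathcal Q_1^{3/2}. \tag{3.7}
\]

Fix $\delta$ so that $C\delta\le1/4$ in (3.7). Along any ray $tF$, the quantity
$\mathcal Q_1+\|F_2\|_1$ varies continuously from $0$ to $\infty$. Choose the point of
the ray where it equals $\alpha m^\nu$. If the constant $\alpha$ is small, (3.7)
gives $\|F_1\|_3^3\le\mathcal Q_1/2$ and $\|u*F\|_\infty\le\delta/4$ at this point.
By (3.6), $\Psi_z\ge\delta\alpha m^\nu/4$ there. Hence $J(z)\ge cm^\nu$.

Assertions (a) and (b) follow by inserting these bounds into the formulas for $\mu$
and $\lambda$. Away from $z=2$ we use (3.4). In particular, $J(z)/\log(z/2)$ is
bounded away from zero exactly when $d\ge2$. \qed

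\section{Auxiliary relations}

\subsection{Known estimates}

The matrix $X_\Lambda$ is the image of a standard Gaussian vector under a linear map
whose norm, as a map into the Hilbert--Schmidt class, is at most $\sqrt{2/b}$. By
Gaussian isoperimetry, if $\Prob\{X_\Lambda\in\mathcal T\}\ge1/2$, then
\[
\Prob\{\operatorname{dist}_\HS(X_\Lambda,\mathcal T)>s\}\le e^{-bs^2/4}. \tag{4.1}
\]
We also use the bound
\[
M_{2k}^{1/2k}\le C\big(1+\sqrt{k/b}\,\big) \tag{4.2}
\]
with an absolute constant $C$. For $\beta=1$ it follows from
\cite[Proposition 2.1 and Lemma 2.2]{BH}. By Wick's formula, the moments for
$\beta=2$ do not exceed those for $\beta=1$.

Let $Y=A_0+\sum_i\xi_iA_i$, where the $A_i$ are Hermitian $n\times n$ matrices and
the $\xi_i$ are independent standard Gaussian variables. Put $\sigma^2=\|\sum_iA_i^2\|$,
and let $v^2$ be the norm of the covariance matrix of the entries of $Y$. Combining
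\cite[Theorem 2.1]{BBH} with Lehner's formula \cite{Le}, as stated in
\cite[Lemma 2.4]{BBH}, gives the following. For every positive definite $\gamma$,
with probability at least $1-e^{-s^2}$,
\[
\lmax(Y)\le\lmax\Big(A_0+\gamma^{-1}+\sum_iA_i\gamma A_i\Big)
+C\big(\sqrt{v\sigma}\,(\log n)^{3/4}+vs\big). \tag{4.3}
\]

\begin{lemma}
Let $|U|\le\exp(b^{1/4})$. Let $X'$ be a Gaussian matrix on $U$ of the type
considered above, with a profile $0\le S'\le S$. Let $\gamma$ be a positive function
on $U$ bounded by a constant. Then $X'\le1/\gamma+S'\gamma+o(1)$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Apply (4.3) with $A_0=-1/\gamma-S'\gamma$ and $s=b^{1/4}$. Here $\sigma^2\le2$,
$v^2\le2/b$, and $\sum_iA_i\gamma A_i=S'\gamma+O(1/b)$.
\end{proof}

\subsection{Resolvents and determinants}

\begin{lemma}
Let $|U|\le\exp(b^{1/4})$ and $r=S1_U$. Let either $Z=1/g+gr$ or $Z=z$, and put
$G=(Z-X_U)^{-1}$.

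\noindent(i) With probability $1-o(1)$, $Z-X_U\ge c$.

\noindent(ii) There is a deterministic function $0<m\le g$ such that
$\ip y{(G-m)y'}\to0$ in probability, uniformly over deterministic unit vectors
$y,y'$. For the first choice of $Z$, $m=g$. For the second, $g-m_x\le g^{2R}$
whenever $B(x,R)\subset U$.

\noindent(iii) Let $\Delta$ be a deterministic Hermitian matrix supported on a set
where $g-m\le\delta$, with $\|\Delta\|_\HS\le C$ and $\lmax(\Delta)\ge1$. Then, with
probability $1-o(1)$,
\[
\lmax(G^{1/2}\Delta G^{1/2})=g\lmax(\Delta)+O(\delta)+o(1).
\]
\end{lemma}

\begin{proof}
Lemma 4.1 with $\gamma=1$ gives $\pm X_U\le1+r+o(1)$. Also $Z-1-r\ge(1-g)^2/g$. This
proves (i), and shows that $T=Z^{-1/2}X_UZ^{-1/2}$ has norm at most $1-c$ with
probability $1-o(1)$. So the series $G=Z^{-1/2}\sum_jT^jZ^{-1/2}$ can be truncated at
a fixed large order.

For fixed $j$, the moments of $\|T\|$ are bounded by (4.1). The Poincar\'e inequality
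then shows that $\ip y{T^jy'}$ has variance $O(1/b)$. The matrix $\E T^j$ is diagonal,
because conjugation by a diagonal matrix of signs preserves the law of $T$.

By Wick's formula, $(\E T^j)_{xx}$ is a finite sum over connected multigraphs rooted
at $x$. Their edges carry factors $S$, and their other vertices are summed over $U$.
A graph that is not a tree contributes $O(1/b)$: bound the factors outside a spanning
tree by $1/b$, and sum over the vertices starting from the leaves.

The sum over all plane trees is the minimal positive solution $m$ of
$m=1/(Z-S_Um)$. The constant $g$ is a supersolution, so $m\le g$. The constant $1$ is
a supersolution even when $S_U$ is replaced by $(1+c)S_U$. So the series of trees
converges geometrically and uniformly. Finally,
\[
g-m=gm\,\big[S_U(g-m)+Z-1/g-gr\big],\qquad gm\le g^2<1 .
\]
Iterating this identity gives the two assertions about $m$, and proves (ii).

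For (iii), discard the eigenvalues of $\Delta$ of modulus at most $\theta$. This changes
the left-hand side by $O(\theta)$ and leaves a matrix $\Delta'$ of rank at most
$C^2/\theta^2$. Let $G'$ be the compression of $G$ to the range of $\Delta'$. By (ii),
$G'=g+O(\delta)+o(1)$ in norm. The non-zero eigenvalues of $G^{1/2}\Delta'G^{1/2}$ are
those of $G'^{1/2}\Delta'G'^{1/2}$. It remains to let $\theta\to0$.
\end{proof}

\begin{lemma}
Let $n=|D|\le Kb$ and fix $\eta>0$. There is a set $\mathcal T$ with
$\Prob\{X_D\in\mathcal T\}=1-o(1)$ and the following property. If
$\operatorname{dist}_\HS(Y,\mathcal T)\le b^{1/4}$ and $A=A_D(z,Y)\ge\eta$, then
\[
\sum_x|(A^{-1})_{xx}-g|=o(b),\qquad\log\det A=F(z)+o(b),
\]
where $F(z)$ is as in (2.7).
\end{lemma}

\begin{proof}
First let $Y=X_D$. The first relation holds with probability $1-o(1)$ by Lemma 4.2
and bounded convergence. For the second, regard $g$ as a variable. Since
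$gA=1+g^2r-gX_D$,
\[
\frac d{dg}\log\det(gA)=\Tr\big[(2gr-X_D)(gA)^{-1}\big]
=g\sum_xr_x+\sum_x(r_x-g^{-2})\big((A^{-1})_{xx}-g\big).
\]
On the event $\pm X_D\le1+r+o(1)$, the middle expression is $O(n)$ uniformly on
$(0,g(z)]$. For each fixed $g$ the last sum is $o(b)$ in probability. Integrating
from $0$ gives the second relation, by bounded convergence.

Let $\mathcal T$ be the set where both relations hold and $A\ge c$. Under a perturbation
of Hilbert--Schmidt norm at most $b^{1/4}$ that ends with $A\ge\eta$, the matrix
$A^{-1}$ changes by $O_\eta(b^{1/4})$ in that norm. So the diagonal of $A^{-1}$, in
$\ell^1$, and $\log\det A$ change by $O_\eta(\sqrt n\,b^{1/4})=o(b)$.
\end{proof}

\subsection{Approximation by sampling}

\begin{lemma}
Let $U$ be finite and $0<\delta<1$. There is a family of at most
$\exp\{C\delta^{-2}\log^2(2|U|)\}$ probability vectors on $U$ with the following
property. For every probability vector $a$ on $U$, some member $\hat a$ of the family
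satisfies $|S(a-\hat a)|\le\delta/b$ on $U$.
\end{lemma}

\begin{proof}
Take the empirical measures of all sequences of $\lceil\delta^{-2}\log(4|U|)\rceil$
sites. Draw such a sequence independently from $a$. Since $0\le bS_{xy}\le1$,
Hoeffding's inequality and a union bound over $x$ show that its empirical measure
has the required property with positive probability.
\end{proof}

\end{document}
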